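# Monge–Ampère leaves and a measure-preserving flow for the geodesic ray of a test configuration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Phong and Sturm attached to every test configuration a weak geodesic ray in the space of Kähler potentials. The ray is known to be $C^{1,1}$ and in general no better, so the Frobenius theorem does not provide a Monge–Ampère foliation. We prove that the foliation nevertheless exists almost everywhere, in every dimension and for every test configuration. Its leaves are unique and run from time $0$ to time $-\infty$. They define an injective flow which transports the Monge–Ampère measures, conserves the velocity, and is symplectic almost everywhere between interior times. We also obtain a convergence rate of sharp order for the Bergman rays. The same results hold for geodesic segments between smooth positively curved metrics on an ample line bundle.

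## 1. Introduction

Let $X$ be a connected projective manifold of dimension $n\ge1$, let $L$ be a very ample line bundle, and let $h$ be a metric on $L$ with curvature $\omega>0$. Let $(\mathcal X,\mathcal L)\to\mathbb C$ be a test configuration for $(X,L)$ of exponent one, with $\mathcal L$ relatively ample. As in [PS07], the general case reduces to this one by passing to a power. We assume nothing about the singularities of $\mathcal X$ or of its central fibre. Put
$$dd^c=\tfrac{i}{2\pi}\partial\bar\partial,\qquad V=\int_X\omega^n,\qquad dV=\omega^n/n!.$$

For large $k$ there are an $L^2(h^k,dV)$-orthonormal basis $(s_j)$ of $H^0(X,kL)$ and integers $\eta_j$ such that $(\tau^{\eta_j}s_j)$ is a $\mathbb C[\tau]$-basis of $H^0(\mathcal X,k\mathcal L)$ [PS07]. The mean of the $\eta_j$ is $ka_0+O(1)$ for a constant $a_0$. Put $\lambda_j=\eta_j-ka_0$ and define the Bergman rays
$$\varphi^k_t=\frac1k\log\Big(k^{-n}\sum_j e^{2t\lambda_j}|s_j|^2\Big),\qquad t\le0 .$$

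The main theorem of [PS07] says that $\phi=\lim_k(\sup_{l\ge k}\varphi^l)^*$ is a weak geodesic ray with $\phi_0=0$. (The normalization in [PS07] changes $\varphi^k_t$ by $O((1+|t|)/k)$ and gives the same limit.) Explicitly, write $w=t+i\theta$ and $\mathbb H=\{t<0\}$. Then $\Omega=\omega+dd^c\phi$ satisfies
$$\Omega\ge0,\qquad\Omega^{n+1}=0\qquad\text{on }X\times\mathbb H.$$
Set $\omega_t=\omega+dd^c\phi_t$ and $\mu_t=\omega_t^n/V$.

A **leaf** over a domain $Q\subset\mathbb H$ is a holomorphic map $\gamma:Q\to X$ such that the local potentials of $\Omega$ are harmonic on its graph. For a smooth geodesic with $\omega_t>0$, the leaves foliate $X\times\mathbb H$ and their holonomy is symplectic. This is the geometric description of geodesics due to Semmes [Se] and Donaldson [Do].

### Previous results

*Regularity.* Phong and Sturm proved that $\phi$ is $C^{1,\alpha}$ [PS10]. Chu, Tosatti and Weinkove improved this to $C^{1,1}_{\rm loc}$ [CTW18]. Toric examples show that $\phi$ need not be $C^2$ [SZ]. Arezzo and Tian constructed analytic rays near infinity when the central fibre is smooth [AT].

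*Leaves.* Bedford and Kalka constructed Monge–Ampère foliations for $C^3$ solutions [BK]. Yang and You recently treated $C^2$ solutions in two complex variables [YY]. On the other side, Dujardin found solutions of class $C^{1,\alpha}$ for all $\alpha<1$ whose Levi current has no holomorphic disc in its support [Du10]. The borderline class $C^{1,1}$ is the subject of a question of Bedford, recalled in [Du10]. Over a disc, Chen and Tian studied foliations by global graphs [CT], but Ross and Witt Nyström showed that such graphs can miss an open set [RW]. To my knowledge, neither almost-everywhere existence nor uniqueness of leaves was known for general rays or segments.

*Approximation.* Berndtsson obtained the uniform rate $\log k/k$ for segments [Be09b, Be18]. Song and Zelditch proved $C^1$ convergence for toric rays [SZ]. For general test configurations, Finski compared the Bergman ray of norms with the $L^2$ norms of $\phi_t$, and studied the associated weighted Bergman kernels [Fi].

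### New results

Let $S_\delta=\{t+i\theta:\ t<0,\ |\theta|<\delta\}$.

**Theorem A.** *There are a constant $B$, a Borel set $X'\subset X$ of full Lebesgue measure, a Borel function $\delta:X'\to(0,1]$, and leaves*
$$\gamma_x:S_{\delta(x)}\to X\quad(x\in X'),\qquad \lim_{t\uparrow0}\gamma_x(t)=x,$$
*with the following properties. Write $F_t(x)=\gamma_x(t)$.*

1. *$\mu_0\{\delta<r\}\le Br$ for $0<r\le1$.*
2. *For every $t<0$, the map $F_t:X'\to X$ is Borel and injective, and $(F_t)_*\omega^n=\omega_t^n$.*
3. *Any leaf, over any domain, whose graph meets the graph of $\gamma_x$ coincides with $\gamma_x$ near the meeting point.*
4. *The velocity $\dot\phi_t$ is constant along the graph of each $\gamma_x$.*
5. *For all $t_0,t_1<0$, the map $F_{t_1}\circ F_{t_0}^{-1}$ is approximately differentiable at $\mu_{t_0}$-almost every point, and its differential pulls $\omega_{t_1}$ back to $\omega_{t_0}$ at $\mu_{t_0}$-almost every point.*

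In particular, for every $t<0$, exactly one germ of leaf passes through $\mu_t$-almost every point of $X\times\{t\}$.

The proof uses a quantitative form of the Phong–Sturm limit, in which no upper envelope is needed.

**Theorem B.** *There is a constant $C$ such that, for all large $k$ and all $t\le0$,*

*(a)* $\displaystyle -\frac{n\log k+C(1+|t|)}{k}\le\varphi^k_t-\phi_t\le\frac C{k^2}$ *on $X$;*

*(b)* $\displaystyle \int_X|\varphi^k_t-\phi_t|\,d\mu_t\le C\Big(\frac{|t|}k+\frac1{k^2}\Big)$.

*(c) Moreover, for each $t<0$, at $\mu_t$-almost every point we have $\varphi^k_t-\phi_t=O(k^{-1})$ and $d\varphi^k_t-d\phi_t=O(k^{-1/2})$.*

Section 8 gives the corresponding theorem for geodesic segments.

**Example.** Take $X=\mathbb P^1$, $L=\mathcal O(2)$, the Fubini–Study metric, and the degeneration $[\tau:z:\tau z^2]$ of a conic to two lines. The monomial $z^j$ has weight $\eta_j=|j-k|$, and $a_0=1/2$. For fixed $t<0$,
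$$\varphi^k_t(1)=-t+\frac1k\log\Big(\frac{2k+1}{2k}\sum_{j=0}^{2k}\binom{2k}j4^{-k}e^{2t|j-k|}\Big)=-t-\frac{\log k}{2k}+O(1/k).$$
So the order $\log k/k$ in (a) is sharp. Here $F_t(z)=e^tz$ for $|z|<1$ and $F_t(z)=e^{-t}z$ for $|z|>1$. On the region $e^t<|z|<e^{-t}$ we have $\Omega=0$, and every holomorphic graph is a leaf. Thus $F_t$ need not have a continuous extension, and uniqueness can fail off the support of $\mu_t$.

### Method

We cut $X\times\mathbb H$ by $n$ random sections of $kL$. This gives a curve with $k^nV$ sheets over $\mathbb H$. The first observation is that the $O(1/k)$ mass estimate of Phong and Sturm bounds the expected number of branch points *per sheet*. Most sheets over a thin half-strip are therefore graphs, and these converge to leaves. Counting graphs by Riemann–Hurwitz is an idea from the theory of laminar currents [BLS, Du03]. The branch-point computation is related to Paul's link between discriminants and the K-energy [Pa].

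The second observation is that the Kodaira maps of the Bergman rays send every leaf to a holomorphic curve which is bounded independently of $k$. Combined with peak sections, this forces uniqueness and Lipschitz dependence of the leaves. Theorem B(a) adapts Berndtsson's argument for segments.

## 2. Known results used

Constants $C$ are independent of $k$, while constants $C_k$ may depend on $k$. Unless stated otherwise, neither depends on $t$. Let $d$ be the distance of $\omega$, and let $\pi:X\times\mathbb H\to\mathbb H$ be the projection. Put $\Omega_k=\omega+dd^c\varphi^k$ on $X\times\mathbb H$ and $\omega^k_t=\omega+dd^c\varphi^k_t$ on $X$.

**(F1)** We have $|\lambda_j|\le Ck$, hence $|\dot\varphi^k_t|\le C$ [PS07, §3.1]. Also $\varphi^k_0=O(k^{-2})$ in $C^\infty$ [Ze].

**(F2)** The ray $\phi$ is continuous up to $t=0$ and is $C^{1,1}_{\rm loc}$ on $X\times\mathbb H$. For large $k$ we have $|\phi-\varphi^k|\le C_k$. The ray is a Perron envelope: it dominates every $\theta$-independent $\omega$-psh function $u\le\phi+O(1)$ with boundary values at most $0$. See [PS10], [Bm16, Proposition 2.7] and [CTW18, Theorem 1.2 and §3], applied on a resolution of $\mathcal X$.

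**(F3)** $\displaystyle\int_{X\times S_1}\Omega_k^{n+1}\le C/k$ [PS07, §4.4].

By (F1) and (F2), $|\phi_t|\le C(1+|t|)$. Fix a large $k_0$, with in particular $k_0\omega+\operatorname{Ric}\omega\ge\omega$. For sections of $kL$, set
$$M_t(s)=\int_X|s|^2e^{-(k-k_0)\phi_t}\,dV .$$
We use three standard theorems.

**(T1)** (Hörmander.) Every smooth $\bar\partial$-closed $kL$-valued $(0,1)$-form $\alpha$ equals $\bar\partial g$ for some $g$ with $M_t(g)\le C\int|\alpha|^2e^{-(k-k_0)\phi_t}dV$.

**(T2)** (Ohsawa–Takegoshi.) For every $x\in X$ there is a nonzero holomorphic section $s$ with $M_t(s)\le C|s(x)|^2e^{-(k-k_0)\phi_t(x)}$.

**(T3)** ([Be09a]; [BP] for nonsmooth weights.) If $w\mapsto\xi_w\in H^0(X,kL)^*$ is holomorphic, then the logarithm of the $M_t$-dual norm of $\xi_w$ is subharmonic on $\mathbb H$.

For $t<0$, call $x$ **regular at time $t$** if $d\phi_t$ is differentiable at $x$ and $\omega_t(x)>0$. Put $J_t(x)=\omega_t^n/\omega^n$ at regular points and $J_t(x)=0$ elsewhere. This function is jointly Borel. By (F2), $\omega_t^n=J_t\omega^n$ as measures. Hence $\mu_t$-almost every point is regular, and
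$$\int_XJ_t^{-1}\,d\mu_t\le1. \tag{2.1}$$

## 3. Proof of Theorem B(a) and (b)

Define $H_t(\sum a_js_j)=\sum e^{-2t\lambda_j}|a_j|^2$. Then
$$k^ne^{k\varphi^k_t(x)}=\sup_{s\ne0}\frac{|s(x)|^2}{H_t(s)}.\tag{3.1}$$

For one fixed large $m$, the defining formula gives $|d\varphi^m_t|\le e^{C(1+|t|)}$. By (F2), the oscillation of $\varphi^k_t$ on balls of radius $e^{-C(1+|t|)}$ is therefore at most $C_k$. On these balls, apply the mean value inequality to $s$ and the Cauchy estimate to the vector $(e^{t\lambda_j}s_j)_j$. This gives
$$\sup_X|s|^2e^{-k\varphi^k_t}\le C_ke^{C|t|}M_t(s),\qquad \omega^k_t\le C_ke^{C|t|}\omega. \tag{3.2}$$
The important point is that the exponent does not depend on $k$.

**Lemma 1.** $H_t\le e^{C|t|}M_t$.

*Proof.* We first prove the inequality with an extra factor $C_k$.

Choose a base change $\tau=\zeta^b$ such that the normalization $\mathcal X'$ of the base-changed family $\mathcal X_b$ has reduced central fibre. The normalization map is an isomorphism away from $\zeta=0$. Hence $\zeta^c\mathcal O_{\mathcal X'}\subset\mathcal O_{\mathcal X_b}$ for some integer $c$. Neither $b$ nor $c$ depends on $k$.

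Let $(T_i)$ be a $\mathbb C[\zeta]$-basis of $H^0(\mathcal X',k\mathcal L)$. Its restriction to each fibre is linearly independent. Give $k\mathcal L$ the Fubini–Study metric of the sections $\tau^{\eta_j}s_j$, and consider
$$(a,\zeta)\longmapsto\sup_{\mathcal X'_\zeta}\Big|\sum a_iT_i\Big|.$$
This function is positive for $a\neq0$, because the fibres are reduced. It is lower semicontinuous, because the projection is open. So it is at least $|a|/C_k$ for $|\zeta|\le1$.

Each $\zeta^cT_i$ is a $\mathbb C[\zeta]$-combination of the $\tau^{\eta_j}s_j$. Taking $\zeta=e^{t/b}$ and using (3.2), we obtain
$$H_t(s)\le C_ke^{2c|t|/b}\sup_X|s|^2e^{-k\varphi^k_t}\le C_ke^{C|t|}M_t(s).\tag{3.3}$$
The shift from $\eta_j$ to $\lambda_j$ multiplies both sides of the first inequality by the same factor.

Now take a unit vector $(c_j)$ and put $\xi_w(\sum a_js_j)=\sum c_ja_je^{-\lambda_jw}$. Its $H_t$-dual norm is $1$. The function $\log\|\xi_w\|^2_{M_t}-C|t|$ is subharmonic on $\mathbb H$ by (T3), and bounded above by (3.3). Its boundary value is $0$, since $M_0=H_0$. By the Phragmén–Lindelöf principle it is nonpositive. As $(c_j)$ is arbitrary, the lemma follows by duality. ∎

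The lower bound in (a) follows from (3.1), Lemma 1 and (T2). The upper bound follows from (F1) and the envelope property in (F2). In particular,
$$|\dot\phi_t|\le C,\qquad |\phi_t|\le C|t|.\tag{3.4}$$

For (b), let $E$ be the Monge–Ampère energy and put
$$\beta_k(t)=E(\varphi^k_t)-E(\phi_t)=\frac1{n+1}\sum_{j=0}^n\int_X(\varphi^k_t-\phi_t)\,(\omega^k_t)^j\wedge\omega_t^{n-j}.$$
We have $(n+1)dd^c\beta_k=\pi_*(\Omega_k^{n+1}-\Omega^{n+1})$. So $\beta_k$ is convex, and $\int\beta_k''\,dt\le C/k$ by (F3). It is bounded on $(-\infty,0]$ by (F2), so $0\le \beta_k'\le C/k$. Since $|\beta_k(0)|\le Ck^{-2}$, we get
$$-\beta_k(t)\le C(|t|/k+k^{-2}).$$
The function $\phi_t-\varphi^k_t+Ck^{-2}$ is nonnegative by (a). Keeping only the term $j=0$ proves (b). ∎

## 4. Existence of leaves

### 4.1 Counting branch points

Let $g_{aj}$, $1\le a\le n$, be independent standard complex Gaussian variables. Put
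$$\sigma_a(x,w)=\sum_jg_{aj}e^{\lambda_jw}s_j(x),\qquad \mathcal C=\{\sigma_1=\dots=\sigma_n=0\}\subset X\times\mathbb H .$$
By Sard's theorem, $\mathcal C$ is almost surely a smooth curve with normal bundle $(kL)^{\oplus n}$. It has no component in a fibre of $\pi$: on such a component, $dw$ would give a nonzero homomorphism $(kL)^{\oplus n}\to\mathcal O$, contradicting ampleness. Thus $\pi:\mathcal C\to\mathbb H$ is a branched cover of degree $k^nV$.

Write $\mathcal C_w$ for its fibre over $w$. The Crofton formula (compare [ShZ]) gives
$$\mathbb E[\mathcal C]=k^n\Omega_k^n,\qquad \mathbb E\sum_{p\in\mathcal C_w}\delta_p=k^n(\omega^k_t)^n.\tag{4.1}$$

**Proposition 2.** *The expected number of ramification points of $\mathcal C$ over $S_\delta$, counted with multiplicity, is at most $C\delta k^n$.*

*Proof.* The ramification divisor is the zero divisor of
$$\rho=\det d_X\sigma\in H^0(\mathcal C,K_X+nkL).$$
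Give $kL$ the metric $h^ke^{-k\varphi^k_t}$, and give $K_X$ the metric induced by $\omega^k_t$. With $J^k=(\omega^k_t)^n/\omega^n$, the curvature of $K_X+nkL$ on $X\times\mathbb H$ is
$$\Theta=nk\,\Omega_k-\operatorname{Ric}\omega+dd^c\log J^k .$$
For a test function $\chi$ on $\mathbb H$, the Poincaré–Lelong formula gives
$$\sum_{\rho(p)=0}\chi(\pi(p))=\int_{\mathbb H}\Big(\sum_{p\in\mathcal C_w}\log|\rho(p)|^2\Big)dd^c\chi+\int_{\mathcal C}\chi\,\Theta.\tag{4.2}$$

Fix $(x,w)$ and condition on $\sigma(x,w)=0$. The form $k\omega^k_t$ is the Fubini–Study form of the sections $e^{\lambda_jw}s_j$. So in orthonormal frames, $d_X\sigma$ is a matrix of independent Gaussians whose common variance does not depend on $(x,w)$. By the Kac–Rice formula, for $f\ge0$,
$$\mathbb E\sum_{p\in\mathcal C_w}f(|\rho(p)|)=c_k(f)\int_X(\omega_t^k)^n=c_k(f)V.$$
This is independent of $w$, and finite for $f=|\log(\cdot)|$. Hence the first term on the right of (4.2) has expectation zero. By (4.1), the expected branch measure is
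$$k^n\Big(nk\,\pi_*\Omega_k^{n+1}-\pi_*(\operatorname{Ric}\omega\wedge\Omega_k^n)+dd^c\mathcal E_k\Big),\qquad \mathcal E_k(t)=\int_X\log J^k\,(\omega^k_t)^n .\tag{4.3}$$

All three terms in the bracket are invariant under translation in $\theta$. We integrate them over $\{a<t<0,\ |\theta|<\delta\}$, using $dd^cf(t)=\frac1{4\pi}f''\,dt\wedge d\theta$.

The first term contributes at most $C\delta$, by (F3).

For the second, use $-\operatorname{Ric}\omega\le C\omega$. We have $\pi_*(\omega\wedge\Omega_k^n)=dd^cP_k$, where
$$P_k(t)=\sum_{j=0}^{n-1}\int_X\varphi^k_t\,\omega^{j+1}\wedge(\omega^k_t)^{n-1-j},\qquad P_k'(t)=n\int_X\dot\varphi^k_t\,\omega\wedge(\omega^k_t)^{n-1}.$$
By (F1), $|P_k'|\le C$. So this term also contributes at most $C\delta$.

The third term contributes $\frac\delta{2\pi}(\mathcal E_k'(0)-\mathcal E_k'(a))$. Integration by parts and (F1) give
$$\mathcal E_k'(0)=n\int_X\dot\varphi^k_0\,dd^c\log J^k\wedge(\omega^k_0)^{n-1}=O(1).$$
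Jensen's inequality and (3.2) give $0\le\mathcal E_k(t)\le C_k+C|t|$. By the mean value theorem there are $a_i\to-\infty$ with $\mathcal E_k'(a_i)\ge-C$, where $C$ is independent of $k$. Letting $a=a_i\to-\infty$ finishes the proof. ∎

A connected cover of $S_\delta$ of degree $m\ge2$ has at least $m-1\ge m/2$ ramification points, by Riemann–Hurwitz. Hence there is a constant $B$ such that
$$\mathbb E\,\#\{\text{components of }\mathcal C\cap\pi^{-1}(S_\delta)\text{ that are graphs}\}\ge(1-B\delta)k^nV.\tag{4.4}$$

### 4.2 Passing to the limit

Identify $L^{-1}$ minus its zero section with $\hat X\setminus\{0\}$, where $\hat X$ is the affine cone over $X$. For $\ell\in L_x^{-1}$ put
$$U(\ell,t)=\log|\ell|^2_h+\phi_t(x).$$
The function $e^U$ is continuous on $\hat X\times(-\infty,0]$. It is comparable to the squared Euclidean norm, locally uniformly in $t$.

Over a simply connected domain $Q$, a holomorphic map $\gamma$ is a leaf exactly when it has a holomorphic lift $\ell$ with $U(\ell(w),t)\equiv0$. We call $\ell$ a **unit lift**. Montel's theorem gives the following principle.

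> $(*)$ Let $\ell_i:Q\to\hat X\setminus\{0\}$ be holomorphic. Suppose the functions $U(\ell_i(w),t)$ are locally uniformly bounded above and tend to $0$ in $L^1_{\rm loc}$. Then a subsequence converges locally uniformly to a unit lift of a leaf.

Indeed, the limit satisfies $e^U=1$ almost everywhere, hence everywhere. In particular, the leaves over $Q$ form a compact subset of the metrizable space $\operatorname{Hol}(Q,X)$.

Call a leaf $\gamma$ **good** if $w\mapsto 1/J_t(\gamma(w))$ is locally integrable. Call $w$ **regular for $\gamma$** if $J_t(\gamma(w))>0$. For a good leaf, almost every $w$ is regular.

**Proposition 3.** *For each $\delta\in(0,1]$ there is a measure $\mathbb P_\delta$ on the leaves over $S_\delta$, of mass at least $1-B\delta$, such that*
$$(\mathrm{ev}_w)_*\mathbb P_\delta\le\mu_t\quad\text{for all }w\in S_\delta.$$
*Here $\mathrm{ev}_w(\gamma)=\gamma(w)$. Moreover, $\mathbb P_\delta$-almost every leaf is good.*

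*Proof.* Let $\mathbb P^k$ be $(k^nV)^{-1}$ times the expected counting measure of the graphs in (4.4). It has mass at least $1-B\delta$. By (4.1),
$$(\mathrm{ev}_w)_*\mathbb P^k\le(\omega^k_t)^n/V.$$
By (4.1) and (F3), the $\mathbb P^k$-integral of the $\Omega_k$-area of the graph is at most $C/k$. Discard the graphs whose $\Omega_k$-area exceeds $k^{-1/2}$. This removes mass at most $Ck^{-1/2}$.

For a remaining graph, regard the restriction of $\Omega_k$ as a measure on $S_\delta$, and let $v\le0$ be its Green potential. Since $S_\delta$ is simply connected, the graph has a holomorphic lift $\ell$ with
$$\log|\ell|_h^2+\varphi^k_t=v.$$
As $k\to\infty$, these potentials tend to $0$ in $L^1_{\rm loc}$, because their masses tend to $0$. By Theorem B(a) and $(*)$, every sequence of remaining graphs with $k\to\infty$ has a subsequence converging to a leaf.

The remaining graphs therefore approach the compact set of leaves uniformly. So a subsequence of the restricted measures converges weakly to a measure $\mathbb P_\delta$ on that set, without loss of mass. Uniform convergence of the potentials gives $(\omega^k_t)^n\to\omega_t^n$ weakly, so the inequality for $\mathrm{ev}_w$ passes to the limit.

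Finally, (2.1) gives $\int J_t(\gamma(w))^{-1}d\mathbb P_\delta(\gamma)\le1$ for each $w$. By Fubini's theorem, almost every leaf is good. ∎

## 5. The Kodaira maps along leaves

For $\ell\in L^{-1}_x$ with $U(\ell,t)=0$, put
$$e^k(x,w)=k^{-n/2}\big(e^{\lambda_jw}s_j(\ell^{\otimes k})\big)_j .$$
This vector is defined up to a scalar of modulus one. By Theorem B(a),
$$|e^k(x,w)|^2=e^{k(\varphi^k_t-\phi_t)(x)}\le e^{C/k}.\tag{5.1}$$
If $\gamma$ is a leaf, a unit lift gives a *holomorphic* representative $e^k_\gamma(w)$ of $e^k(\gamma(w),w)$. By (5.1), it satisfies Cauchy estimates that are independent of $k$ and $\gamma$.

We use the pseudometric $D(a,b)=\min_{|\alpha|=1}|a-\alpha b|$. Note that $|a\wedge b|\le|a|\,D(a,b)$.

**Lemma 4.** *(i) For $t=0$, and uniformly for $t$ in compact subsets of $(-\infty,0)$,*
$$D(e^k(x,w),e^k(y,w))\le C\sqrt k\,d(x,y).$$

*Now let $x$ be regular at time $t<0$, let $k\to\infty$ along any sequence, and let $y_k\in X$.*

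*(ii) If $\sqrt k\,d(x,y_k)\to\infty$, then*
$$\liminf D(e^k(x,w),e^k(y_k,w))^2\ge e^{-C(1+|t|)}J_t(x).$$

*(iii) If $\sqrt k\,d(x,y_k)$ stays in a compact subset of $(0,\infty)$, then*
$$\liminf|e^k(x,w)\wedge e^k(y_k,w)|>0.$$

*Proof.* (i) By (F2), there are coordinates $z$ centred at $x$ and a frame $\mathbf e$ of $L$ such that the weight $u=-\log|\mathbf e|_h^2+\phi_t$ satisfies $|u|\le C|z|^2$. In this frame $e^k=e^{-ku/2}\Psi$, with $\Psi$ holomorphic in $z$. By (5.1), $|\Psi|\le C$ on $|z|\le2k^{-1/2}$. The Cauchy estimate proves (i) for $|z(y)|\le k^{-1/2}$. For other $y$, (5.1) suffices.

The same frames give the mean value inequality
$$k^{-n}|s(y)|^2e^{-k\phi_t(y)}\le C_t\int_{B(y,k^{-1/2})}|s|^2e^{-k\phi_t}dV.\tag{5.2}$$

For (ii) and (iii) we use Tian's peak sections at a point of twice differentiability, as in [Bm09]. Choose the coordinates and frame so that $u=\pi|z|^2+o(|z|^2)$. At $x$, the form $dV$ is then $J_t(x)^{-1}$ times Lebesgue measure. Let $\chi$ be a fixed cutoff, equal to $1$ near $x$ and supported where $u\ge|z|^2$. For a polynomial $p$, consider
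$$\chi\,k^{n/2}p(\sqrt k z)\,\mathbf e^k.$$
Its $\bar\partial$ is exponentially small in $L^2(e^{-k\phi_t})$. By (T1), it differs from a holomorphic section $s_{p,k}$ by an exponentially small amount in this norm. Dominated convergence and the mean value inequality give
$$\int_X|s_{p,k}|^2e^{-k\phi_t}dV\to\frac1{J_t(x)}\int_{\mathbb C^n}|p|^2e^{-\pi|v|^2},\qquad k^{-n/2}\frac{s_{p,k}}{\mathbf e^k}\Big(\frac v{\sqrt k}\Big)\to p(v),$$
the latter locally uniformly in $v$. If $\sqrt k\,d(x,y_k)\to\infty$, then (5.2) also gives $k^{-n}|s_{p,k}|^2e^{-k\phi_t}(y_k)\to0$.

For any section $s$, the number $k^{-n/2}s(\ell^{\otimes k})$ is the value at $e^k$ of a linear functional of norm $H_t(s)^{1/2}$. Let $\Lambda_p$ be the functional given by $s_{p,k}$. By Lemma 1 its norm is bounded in $k$, and
$$\limsup\|\Lambda_1\|^2\le e^{C(1+|t|)}/J_t(x).$$

In case (ii), $|\Lambda_1|$ tends to $1$ at $e^k(x,w)$ and to $0$ at $e^k(y_k,w)$. This proves (ii).

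In case (iii), pass to a subsequence with $\sqrt kz(y_k)\to v\neq0$, and take $p$ linear with $p(v)=1$. The determinant of $(\Lambda_1,\Lambda_p)$ on the pair $(e^k(x,w),e^k(y_k,w))$ has modulus tending to $e^{-\pi|v|^2/2}>0$. This proves (iii). ∎

*Proof of Theorem B(c).* At a regular point, the functional $\Lambda_1$ shows that $\liminf|e^k(x,t)|>0$. In the frame used for (i),
$$k(\varphi^k_t-\phi_t)=\log|\Psi|^2-ku.$$
Here $u(x)=0$, $du(x)=0$ and $|d\Psi(x)|\le C\sqrt k$. Both estimates follow. ∎

## 6. Rigidity of good leaves

In a chart, let $u(z,w)=-\log|\mathbf e|^2_h+\phi_t(z)$ be a local potential of $\Omega$. The next lemma is classical for smooth potentials [BK].

**Lemma 5.** *Along the graph of a leaf, the functions $\partial u/\partial z_a$ and $\partial u/\partial w$ are holomorphic.*

*Proof.* Let $\Gamma(w)=(\gamma(w),w)$, and let $b(w)\in\mathbb C^{n+1}$ be holomorphic. For $\epsilon>0$, the function $\epsilon^{-1}(u(\Gamma+\epsilon b)-u(\Gamma))$ is subharmonic. Since $u$ is $C^1$, it converges locally uniformly to $2\operatorname{Re}(\partial u(\Gamma)\cdot b)$.

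Using $\pm b$ and $\pm ib$, we see that $\partial u(\Gamma)\cdot b$ is harmonic. So for each component $\xi$ of $\partial u(\Gamma)$, both $\xi$ and $w\xi$ are harmonic. This forces $\partial_{\bar w}\xi=0$. ∎

**Lemma 6.** *Let $\gamma$ be a good leaf and $\gamma_j$ arbitrary leaves over a disc containing $w_0$. Put $\epsilon_j(w)=d(\gamma(w),\gamma_j(w))$. Suppose $k_j\to\infty$ and $\sqrt{k_j}\,\epsilon_j(w_0)\to0$. Then it is impossible that $\sqrt{k_j}\,\epsilon_j(w)\to\infty$ for almost every $w$.*

*Proof.* By Lemma 4(i), we can choose the unit lifts so that $e^{k_j}_\gamma-e^{k_j}_{\gamma_j}$ tends to $0$ at $w_0$. These maps are holomorphic and uniformly bounded. Hence, near $w_0$,
$$\limsup_j|e^{k_j}_\gamma(w)-e^{k_j}_{\gamma_j}(w)|\le C|w-w_0|.$$
Suppose $\sqrt{k_j}\epsilon_j\to\infty$ almost everywhere. Lemma 4(ii) then gives $J_t(\gamma(w))\le C|w-w_0|^2$ for almost every $w$ near $w_0$. But $|w-w_0|^{-2}$ is not locally integrable, so $\gamma$ is not good. ∎

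**Proposition 7.** *Let $\gamma$ be a good leaf over $Q$, and let $w_0\in Q$.*

*(i) Any leaf defined near $w_0$ with value $\gamma(w_0)$ at $w_0$ coincides with $\gamma$ near $w_0$.*

*(ii) If $w_0$ is regular for $\gamma$ and $K\subset Q$ is compact, there is $C_\gamma=C(\gamma,w_0,K,Q)$ such that every leaf $\tilde\gamma$ over $Q$ satisfies*
$$\sup_Kd(\gamma,\tilde\gamma)\le C_\gamma\,d(\gamma(w_0),\tilde\gamma(w_0)).$$

*Proof.* Part (i) is Lemma 6 for a constant sequence $\gamma_j$.

For (ii), regular points are dense in $Q$. By chaining overlapping discs, we may assume that $K$ is a closed disc containing $w_0$. We may also assume that $K$ lies in an open disc $\Delta\Subset Q$ such that $\gamma(\overline\Delta)$ lies in a chart on which $L$ is trivial.

If (ii) fails, there are leaves $\gamma_j$ and integers $k_j\to\infty$ with
$$\sqrt{k_j}\,\epsilon_j(w_0)\to0,\qquad\sqrt{k_j}\,\sup_K\epsilon_j\to\infty.\tag{6.1}$$

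We use the following form of Montel's theorem. If $N_j$ are locally uniformly bounded holomorphic maps into Hilbert spaces, then a subsequence of $|N_j|$ converges locally uniformly, and the zero set of the limit is complex analytic. To see this, take a limit $\kappa(a,b)$ of the kernels $\langle N_j(a),N_j(b)\rangle$. By Cauchy–Schwarz, $\kappa(a,a)=0$ if and only if $\kappa(a,b)=0$ for all $b$.

*Step 1: after passing to a subsequence, $q_j=|e^{k_j}_\gamma\wedge e^{k_j}_{\gamma_j}|$ tends to $0$ locally uniformly on $\Delta$.*

Otherwise the limit of $q_j$ is positive outside a discrete set. Lemma 4(i) then gives $\liminf\sqrt{k_j}\epsilon_j(w)>0$ outside that set. Choose integers $l_j$ with $l_j/k_j\to\infty$ and $\sqrt{l_j}\epsilon_j(w_0)\to0$. The sequence $l_j$ contradicts Lemma 6.

*Step 2: rescaling around $\gamma$.*

By Lemma 5 and (F2),
$$u(\gamma(w)+y,w)=2\operatorname{Re}\big(f(w)+\xi(w)\cdot y\big)+O(|y|^2),$$
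with $f$ and $\xi$ holomorphic on $\Delta$. With $y=v/\sqrt k$, define the holomorphic map
$$\Psi_k(w,v)=k^{-n/2}e^{-k(f(w)+\xi(w)\cdot y)}\Big(e^{\lambda_iw}\frac{s_i}{\mathbf e^k}(\gamma(w)+y)\Big)_i .$$
It equals $e^k(\gamma(w)+v/\sqrt k,w)$ times a scalar of modulus $e^{O(|v|^2)}$. Hence the maps
$$N_j(w,v)=\Psi_{k_j}(w,0)\wedge\Psi_{k_j}(w,v)$$
are locally uniformly bounded on $\Delta\times\mathbb C^n$. Pass to a subsequence, and let $Z$ be the analytic zero set of $\lim|N_j|$.

By Lemma 4(iii), $Z\cap\{v\ne0\}$ has no point over a regular $w$. A nonconstant holomorphic function on an irreducible analytic set has an open set in its image. So $w$ is constant on each irreducible component of $Z\cap\{v\neq0\}$. The components are locally finite. Therefore
$$P=\{w\in\Delta:\ (w,v)\in Z\text{ for some }|v|=1\}$$
is locally finite in $\Delta$, and $w_0\notin P$.

*Step 3: trapping $\gamma_j$.*

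Let $\Sigma\subset\Delta\setminus P$ be the union of a circle enclosing $K$ and a path from this circle to $w_0$. For large $j$, we have $|N_j|\ge c>0$ on $\Sigma\times\{|v|=1\}$. By Step 1, for large $j$ and all $w\in\Sigma$, the point $\gamma_j(w)$ therefore avoids the coordinate sphere of radius $k_j^{-1/2}$ around $\gamma(w)$.

At $w_0$ it lies inside this sphere, by (6.1). Since $\Sigma$ is connected, $|\gamma_j-\gamma|<k_j^{-1/2}$ on $\Sigma$.

Compactness of the set of leaves and the identity theorem now give $\gamma_j\to\gamma$ locally uniformly on $\Delta$. So, for large $j$, $\gamma_j$ maps the disc bounded by the circle into the chart. The maximum principle gives $\sup_K\epsilon_j\le Ck_j^{-1/2}$, contradicting (6.1). ∎

## 7. Proof of Theorem A

### Step 1. The flow at negative times

Put $t_*=-1/2$ and $\mu_*=\mu_{t_*}$. For each rational $r\in(0,1]$, choose a $\sigma$-compact set of good leaves carrying $\mathbb P_r$. By Proposition 7(i), $\mathrm{ev}_{t_*}$ is injective on this set. Its image $A_r\subset X$ is Borel, and so is the inverse map. By Proposition 3,
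$$(\mathrm{ev}_{t_*})_*\mathbb P_r=g_r\mu_*,\qquad0\le g_r\le1_{A_r},\qquad\int g_r\,d\mu_*\ge1-Br.$$

Thus $A=\bigcup_r A_r$ has full $\mu_*$-measure. For $x\in A$, let $\delta(x)=\sup\{r:x\in A_r\}$. Then
$$\mu_*\{\delta<r\}\le Br\qquad(0<r\le1).\tag{7.1}$$
By Proposition 7(i), the leaves through $(x,t_*)$ glue to a good leaf $\gamma^x$ over $S_{\delta(x)}$, and distinct points $x$ give disjoint graphs. So $G_t(x)=\gamma^x(t)$ is an injective Borel map for each $t<0$.

Proposition 3 gives $(G_t)_*(g_r\mu_*)\le\mu_t$. Letting $r\to0$ and comparing total masses yields
$$(G_t)_*\mu_*=\mu_t.\tag{7.2}$$

### Step 2. Leaves reach $t=0$

Let $\gamma$ be a leaf over $S_r$, with $r\le1$, and let $-r/2<t<0$. Consider the disc of centre $t$ and radius $|t|$. On it we have $\gamma^*\omega=-dd^c(\phi\circ\gamma)$, and $|\phi\circ\gamma|\le C|t|$ by (3.4). Integrating against a cutoff shows that $\gamma$ has $\omega$-area at most $C|t|$ over the concentric disc of half the radius.

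The Cauchy estimate for a unit lift shows that $\gamma$ maps the concentric disc of radius $c|t|$ into one chart of a fixed finite atlas. Here $c>0$ is uniform. The mean value inequality for $\gamma'$ then gives $|\gamma'(t)|^2\le C/|t|$.

Hence $G_0(x)=\lim_{t\uparrow0}G_t(x)$ exists, and
$$d(G_t(x),G_0(x))\le C|t|^{1/2}\qquad(|t|<\delta(x)/2).\tag{7.3}$$
Since $\mu_t\to\mu_0$ weakly, (7.2) also holds for $t=0$.

### Step 3. $G_0$ is injective almost everywhere

Fix $r>0$ and $t\in(-r/2,0)$, and let $A'=\{\delta>r\}$. Put
$$b_k(x)=D\big(e^k(G_tx,t),\,e^k(G_0x,0)\big).$$
We claim that
$$\limsup_{k\to\infty}\int_{A'}b_k\,d\mu_*\le C|t|^{1/2}.\tag{7.4}$$

Let $x\in A'$ and $a\in[t,0)$. Apply Parseval's identity to $e=e^k_{\gamma^x}$ on the disc of centre $a$ and radius $|a|$. By (5.1),
$$a^2|e'(a)|^2\le e^{C/k}-|e(a)|^2\le C\Big(\frac1k+k\,|\varphi^k_a-\phi_a|(G_ax)\Big).$$
Theorem B(b), (7.2) and Cauchy–Schwarz give
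$$\int_{A'}|e'(a)|\,d\mu_*\le C\big(|a|^{-1/2}+k^{-1/2}|a|^{-1}\big).$$
Integrate this over $a\in[t,t_k]$, where $t_k=-k^{-2}$. The result is at most $C|t|^{1/2}+Ck^{-1/2}\log k$.

It remains to pass from $t_k$ to $0$. At a fixed point of $X$, each nonzero coordinate of $e^k$ has logarithmic time derivative $\lambda_j-k\dot\phi/2=O(k)$. Together with Lemma 4(i) at time $0$ and (7.3), this gives
$$D\big(e^k(G_{t_k}x,t_k),e^k(G_0x,0)\big)\le Ck|t_k|+C\sqrt k\,|t_k|^{1/2}\longrightarrow0 .$$
This proves (7.4).

Now disintegrate $\mu_*=\int\nu_y\,d\mu_0(y)$ along $G_0$, and put
$$m=\int\nu_y\otimes\nu_y\,d\mu_0(y).$$
Both marginals of $m$ equal $\mu_*$, and $G_0x=G_0x'$ for $m$-almost every $(x,x')$. Let $W=\{(x,x')\in A'\times A':x\ne x'\}$.

On $W$ we have $G_tx\neq G_tx'$. Lemma 4(ii) and the triangle inequality for $D$ give, $m$-almost everywhere on $W$,
$$J_t(G_tx)^{1/2}\le C\liminf_k\big(b_k(x)+b_k(x')\big).$$
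By Fatou's lemma and (7.4), $\int_WJ_t(G_tx)^{1/2}dm\le C|t|^{1/2}$. Hölder's inequality, (7.2) and (2.1) now give
$$m(W)\le\Big(\int_WJ_t(G_tx)^{1/2}dm\Big)^{2/3}\Big(\int J_t(G_tx)^{-1}dm\Big)^{1/3}\le C|t|^{1/3}.$$

Let $t\to0$ and then $r\to0$. We find that $m$ is carried by the diagonal, so almost every $\nu_y$ is a Dirac mass. After removing a null set from $A$, the map $G_0$ is therefore injective.

Put $X'=G_0(A)$. This set is Borel by the Lusin–Souslin theorem, and it has full $\mu_0$-measure. Relabel the leaves and the function $\delta$ by means of $G_0$, so that $F_t=G_t\circ G_0^{-1}$.

Assertions 1 and 2 follow from (7.1) and (7.2). Assertion 3 is Proposition 7(i). For assertion 4, the function $\partial u/\partial w=\dot\phi/2$ is real, and it is holomorphic along each leaf by Lemma 5. Hence it is constant there.

### Step 4. The flow is symplectic

Let $f=F_{t_1}\circ F_{t_0}^{-1}$. For $r>0$, let $K_r$ be the set of points of $F_{t_0}(\{\delta>r\})$ that are regular at time $t_0$. As $r\to0$, these sets exhaust $\mu_{t_0}$. By Proposition 7(ii),
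$$\limsup_{K_r\ni y'\to y}\frac{d(f(y),f(y'))}{d(y,y')}<\infty\qquad(y\in K_r).$$
By the Stepanov–Federer theorem [Fe, 3.1.8], $f$ is approximately differentiable almost everywhere on $K_r$.

Fix a density point $y$ of $K_r$ at which $f$ is approximately differentiable and such that $f(y)$ is regular at time $t_1$. By assertion 2, $\mu_{t_0}$-almost every point of $K_r$ qualifies. Let $\gamma$ be the leaf through $(y,t_0)$.

Given $v\in T_yX$, choose $y_j\in K_r$ and $r_j\downarrow0$ such that, in coordinates,
$$(y_j-y)/r_j\to v,\qquad(f(y_j)-f(y))/r_j\to df(v).$$
Let $\gamma_j$ be the leaf over $S_r$ through $(y_j,t_0)$. By Proposition 7(ii) and Montel's theorem, a subsequence of $(\gamma_j-\gamma)/r_j$ converges to a holomorphic section $Y$ of $\gamma^*TX$. It satisfies $Y(t_0)=v$ and $Y(t_1)=df(v)$.

In each chart, the quotients $(u_z(\gamma_j,w)-u_z(\gamma,w))/r_j$ are holomorphic by Lemma 5 and locally bounded by (F2). After extracting again, they converge to a holomorphic function $\Xi$. At every $w$ that is regular for $\gamma$,
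$$\Xi_a=\sum_b\big(u_{ab}Y^b+u_{a\bar b}\overline{Y^b}\big).$$

Let $(\tilde Y,\tilde\Xi)$ come from a second vector $\tilde v$. Since $u_{ab}$ is symmetric, at every regular $w$ we have
$$\Xi\cdot\tilde Y-\tilde\Xi\cdot Y=\sum_{a,b} u_{a\bar b}\big(\tilde Y^a\overline{Y^b}-Y^a\overline{\tilde Y^b}\big)=2\pi i\,\omega_t(Y,\tilde Y),$$
where on the right $Y$ and $\tilde Y$ are viewed as real tangent vectors.

The left side is holomorphic, and it is purely imaginary almost everywhere. So it is locally constant. The right side shows that the constants agree on overlapping charts. Since $t_0$ and $t_1$ are both regular for $\gamma$, we conclude that
$$\omega_{t_1}(df(v),df(\tilde v))=\omega_{t_0}(v,\tilde v).$$
This proves assertion 5 and completes the proof of Theorem A. ∎

## 8. Geodesic segments

**Theorem C.** *Let $\psi$ be smooth with $\omega+dd^c\psi>0$, and let $(\phi_t)_{-1\le t\le0}$ be Chen's geodesic [Ch] with $\phi_{-1}=\psi$ and $\phi_0=0$. Then Theorem A holds for times in $(-1,0)$, with $S_\delta$ replaced by $\{-1<t<0,\ |\theta|<\delta\}$. Moreover, $F_{-1}=\lim_{t\downarrow-1}F_t$ exists, is injective on a set of full measure, and pushes $\omega^n$ forward to $(\omega+dd^c\psi)^n$.*

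*Proof.* As in [PS06], choose the orthonormal basis $(s_j)$ and real numbers $\lambda_j$ so that $(e^{-\lambda_j}s_j)$ is orthonormal for $he^{-\psi}$ and its volume form. Then $|\lambda_j|\le Ck$, and $\varphi^k_t-\phi_t=O(k^{-2})$ in $C^\infty$ at both endpoints. The geodesic is the Perron envelope, and it is $C^{1,1}$ by [CTW17]. At both endpoints, the Bergman expansion gives
$$\frac d{dt}E(\varphi^k_t)=\frac{2\,n!}{k^{n+1}}\sum_j\lambda_j+O(1/k).$$
Subtracting the two values gives (F3).

Integrality of the weights and the end $t=-\infty$ entered the preceding proofs in only three places.

- In Lemma 1, use instead that $H_{-1}$ and $M_{-1}$ are comparable uniformly in $k$. Then (T3) and the maximum principle on the strip give the same conclusion.
- In Theorem B(b), $\beta_k=O(k^{-2})$ at both endpoints and $\int\beta_k''\,dt\le C/k$. Hence $|\beta_k'|\le C/k$.
- In Proposition 2, take $a=-1$. The bound $\mathcal E_k'(-1)=O(1)$ is proved in the same way as the bound at $0$.

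The remaining arguments are unchanged. Steps 2 and 3 of §7 apply at $t=-1$ after exchanging the endpoints. ∎

**Scope.** The symplectic property is proved between interior times. At the endpoints we prove that the flow is an isomorphism of measure spaces, but we do not claim approximate differentiability there. The method needs a polarization, so it does not cover transcendental Kähler classes or arbitrary local $C^{1,1}$ solutions.

## References

- [AT] C. Arezzo, G. Tian, *Infinite geodesic rays in the space of Kähler potentials*, Ann. Sc. Norm. Super. Pisa (5) 2 (2003).
- [BK] E. Bedford, M. Kalka, *Foliations and complex Monge–Ampère equations*, Comm. Pure Appl. Math. 30 (1977).
- [BLS] E. Bedford, M. Lyubich, J. Smillie, *Polynomial diffeomorphisms of $\mathbb C^2$, IV*, Invent. Math. 112 (1993).
- [Bm09] R. Berman, *Bergman kernels and equilibrium measures for line bundles over projective manifolds*, Amer. J. Math. 131 (2009).
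- [Bm16] R. Berman, *K-polystability of $\mathbb Q$-Fano varieties admitting Kähler–Einstein metrics*, Invent. Math. 203 (2016).
- [Be09a] B. Berndtsson, *Curvature of vector bundles associated to holomorphic fibrations*, Ann. of Math. 169 (2009).
- [Be09b] B. Berndtsson, *Positivity of direct image bundles and convexity on the space of Kähler metrics*, J. Differential Geom. 81 (2009).
- [Be18] B. Berndtsson, *Probability measures associated to geodesics in the space of Kähler metrics*, in *Algebraic and Analytic Microlocal Analysis*, Springer, 2018.
- [BP] B. Berndtsson, M. Păun, *Bergman kernels and the pseudoeffectivity of relative canonical bundles*, Duke Math. J. 145 (2008).
- [Ch] X. X. Chen, *The space of Kähler metrics*, J. Differential Geom. 56 (2000).
- [CT] X. X. Chen, G. Tian, *Geometry of Kähler metrics and foliations by holomorphic discs*, Publ. Math. IHÉS 107 (2008).
- [CTW17] J. Chu, V. Tosatti, B. Weinkove, *On the $C^{1,1}$ regularity of geodesics in the space of Kähler metrics*, Ann. PDE 3 (2017).
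- [CTW18] J. Chu, V. Tosatti, B. Weinkove, *$C^{1,1}$ regularity for degenerate complex Monge–Ampère equations and geodesic rays*, Comm. PDE 43 (2018); arXiv:1707.03660.
- [Do] S. K. Donaldson, *Symmetric spaces, Kähler geometry and Hamiltonian dynamics*, Amer. Math. Soc. Transl. 196 (1999).
- [Du03] R. Dujardin, *Laminar currents in $\mathbb P^2$*, Math. Ann. 325 (2003).
- [Du10] R. Dujardin, *Wermer examples and currents*, Geom. Funct. Anal. 20 (2010); arXiv:0904.4179.
- [Fe] H. Federer, *Geometric Measure Theory*, Springer, 1969.
- [Fi] S. Finski, *Geometry at the infinity of the space of positive metrics*, arXiv:2305.15300; *Toeplitz operators, submultiplicative filtrations and weighted Bergman kernels*, arXiv:2411.05566.
- [Pa] S. T. Paul, *Hyperdiscriminant polytopes, Chow polytopes, and Mabuchi energy asymptotics*, Ann. of Math. 175 (2012).
- [PS06] D. H. Phong, J. Sturm, *The Monge–Ampère operator and geodesics in the space of Kähler potentials*, Invent. Math. 166 (2006).
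- [PS07] D. H. Phong, J. Sturm, *Test configurations for K-stability and geodesic rays*, J. Symplectic Geom. 5 (2007); arXiv:math/0606423.
- [PS10] D. H. Phong, J. Sturm, *Regularity of geodesic rays and Monge–Ampère equations*, Proc. Amer. Math. Soc. 138 (2010); arXiv:0908.0556.
- [RW] J. Ross, D. Witt Nyström, *Harmonic discs of solutions to the complex homogeneous Monge–Ampère equation*, Publ. Math. IHÉS 122 (2015).
- [Se] S. Semmes, *Complex Monge–Ampère and symplectic manifolds*, Amer. J. Math. 114 (1992).
- [ShZ] B. Shiffman, S. Zelditch, *Distribution of zeros of random and quantum chaotic sections of positive line bundles*, Comm. Math. Phys. 200 (1999).
- [SZ] J. Song, S. Zelditch, *Test configurations, large deviations and geodesic rays on toric varieties*, Adv. Math. 229 (2012).
- [YY] Y. Yang, Z. You, *Foliations and laminar currents for $C^2$ maximal plurisubharmonic functions*, arXiv:2610.28262.
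- [Ze] S. Zelditch, *Szegő kernels and a theorem of Tian*, Int. Math. Res. Not. (1998).
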